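\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\proof}{{\sc Proof.} \quad}
\newcommand{\qed}{{}\hfill $\square$ \par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pO}{\partial\Omega}
\newcommand{\io}{\int_\Omega}
\newcommand{\F}{{\cal F}}
\newcommand{\D}{{\cal D}}
\newcommand{\E}{{\cal E}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cS}{{\cal S}}
\newcommand{\tm}{T_{max}}

\begin{document}
\title{The exact range of exponents for finite-time blowup in the parabolic-parabolic quasilinear Keller-Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}
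\maketitle

\begin{abstract}
\noindent
We consider the fully parabolic Keller-Segel system with diffusivity $(u+1)^{-p}$ and sensitivity $u(u+1)^{q-1}$ in a ball of $\R^n$, $n\ge2$. We prove that it has a solution blowing up in finite time if and only if $q>0$ and $p+q\ge\frac2n$. For $p+q>\frac2n$ this settles the conjecture that every $q>0$ allows finite-time blowup, and the mass can be prescribed arbitrarily. On the critical line $p+q=\frac2n$ we obtain blowup, in every dimension $n\ge2$, for all masses above an explicit number. For decaying diffusivities the proof uses a maximum principle in place of the Liapunov functional. It applies to more general nonlinearities and, in the supercritical case, also to $n=1$.
\end{abstract}

\section{Introduction}\label{section1}
We study the occurrence of finite-time blowup in the parabolic-parabolic Keller-Segel system
\begin{equation}\label{0}
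\left\{\begin{array}{ll}
u_t=\nabla\cdot(\phi(u)\nabla u)-\nabla\cdot(\psi(u)\nabla v), & x\in\Omega,\ t>0,\\[1mm]
v_t=\Delta v-v+u, & x\in\Omega,\ t>0,\\[1mm]
\frac{\partial u}{\partial\nu}=\frac{\partial v}{\partial\nu}=0, & x\in\pO,\ t>0,\\[1mm]
u(x,0)=u_0(x),\quad v(x,0)=v_0(x), & x\in\Omega.
\end{array}\right.
\end{equation}
Here $\Omega=B_R\subset\R^n$ is a ball, and $u_0\in C^0(\bar\Omega)$ and $v_0\in W^{1,\infty}(\Omega)$ are positive in $\bar\Omega$. Throughout, $\phi(s)$ and $\psi(s)/s$ are positive functions of class $C^2([0,\infty))$. The main example is
\begin{equation}\label{proto}
\phi(s)=(s+1)^{-p},\qquad \psi(s)=s(s+1)^{q-1},\qquad p,q\in\R .
\end{equation}

The system goes back to \cite{KS}. It describes cells of density $u$ which are attracted by a signal $v$ that they secrete, and the nonlinearities account for volume filling \cite{PH}. For \eqref{proto} and $n\ge2$, all solutions are global and bounded if $p+q<\frac2n$ \cite{TW}, while unbounded solutions exist if $p+q>\frac2n$ \cite{W10}. It is harder to decide whether a solution can become unbounded in finite time. For parabolic-elliptic simplifications with $p+q>\frac2n$ this is determined by the sign of $q$, see \cite{WD,La}.

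For the fully parabolic semilinear system, a special blowup solution in the plane was constructed in \cite{HV}. Winkler \cite{W13} later proved finite-time blowup for $n\ge3$ by estimating the Liapunov functional by a sublinear power of its dissipation rate. Cie\'slak and Stinner \cite{CS12}, whose paper is our starting point, extended this method to \eqref{0} under the hypothesis $\psi(s)\ge c_0s$. For \eqref{proto} their theorem gives finite-time blowup when $n\ge3$, $p+q>\frac2n$ and $q\ge1$. They went on to treat $n=2$ in \cite{CS14} and $p\le0$ in \cite{CS15}. They also showed that some lower bound on $\psi$ is needed, and it is now known that all solutions are global if $q\le0$ \cite{W19}.

These results led to the conjecture that finite-time blowup occurs whenever $p+q>\frac2n$ and $q>0$, see \cite{W19,CF}. In the remaining range $p>0$, $0<q<1$, the best result we know of is due to Cao and Fuest \cite{CF}; see also the recent account in \cite{CF26}. It requires
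\[
n(n-1)\min\{p,1-q\}<2\big(n+1-n(p+q)\big),
\]
and thus in particular $p+q<1+\frac1n$. On the critical line $p+q=\frac2n$, unboundedness for large mass is shown in \cite{W22}. Finite-time blowup on this line seems to be known only for $q=1$ and $n\le4$: see \cite{MW,Mi} for $n=2$, and \cite{LM} for $n\in\{3,4\}$ with porous medium diffusion.

We prove the conjecture and also treat the critical line. Let
\[
m_n:=|B_1|\,\big(n(n+2)\big)^{n/2},\qquad\mbox{so that } m_2=8\pi .
\]

\begin{theo}\label{theo1}
Let $n\ge2$ and $R>0$, and let $\phi,\psi$ be given by \eqref{proto}. Then \eqref{0} has a solution which blows up in finite time if and only if
\[
q>0\qquad\mbox{and}\qquad p+q\ge\frac2n .
\]
In that case there is such a solution which is radially symmetric and satisfies $\io u_0=m$, for every $m>0$ if $p+q>\frac2n$, and for every $m>m_n$ if $p+q=\frac2n$.
\end{theo}

The new cases are contained in the next two theorems. The first one only needs that, for some $p>0$, $q>0$, $C>0$ and all $s\ge1$,
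\begin{equation}\label{growth}
\frac1C\le s^p\phi(s)\le C,\quad |\phi'(s)|\le Cs^{-p-1},\quad \frac1C\le\frac{\psi(s)}{s^q}\le C,\quad\mbox{and}\quad \lim_{s\to\infty}\frac{s\psi'(s)}{\psi(s)}=q .
\end{equation}
We write $\tm$ for the maximal existence time.

\begin{theo}\label{theo2}
Let $n\ge1$, $R>0$ and $T>0$, and assume \eqref{growth} with $p>0$ and $q>0$.
\begin{enumerate}
\item[(i)] Let $p+q>\frac2n$ and $1<p_0<\frac{n(p+q)}2$. Let $u_*\in C^0(\bar\Omega)$ and $v_*\in C^2(\bar\Omega)$ be positive and radial with $\partial_\nu v_*=0$ on $\pO$. Then every neighborhood of $(u_*,v_*)$ in $L^{p_0}(\Omega)\times W^{2,p_0}(\Omega)$ contains smooth positive radial data $(u_0,v_0)$ with $\io u_0=\io u_*$ and $\tm\le T$.
\item[(ii)] Let $n\ge2$, $p+q=\frac2n$ and $m>m_n$, and assume \eqref{proto}. Then there are smooth positive radial data with $\io u_0=m$ and $\tm\le T$.
\end{enumerate}
In both cases the origin is the only blowup point of $u$.
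\end{theo}

On the rest of the critical line we use the Liapunov functional and its dissipation rate,
\[
\F(u,v):=\frac12\io|\nabla v|^2+\frac12\io v^2-\io uv+\io G(u),\qquad G(s):=\int_1^s\!\int_1^\sigma\frac{\phi(\tau)}{\psi(\tau)}\,d\tau\,d\sigma,
\]
\[
\D(u,v):=\io(\Delta v-v+u)^2+\io\psi(u)\Big|\frac{\phi(u)}{\psi(u)}\nabla u-\nabla v\Big|^2 .
\]

\begin{theo}\label{theo3}
Let $n\ge2$ and $R>0$, and assume \eqref{proto} with $p\le0$ and $p+q=\frac2n$. For $M\ge m>0$ there is $K(m,M)>0$ such that all radial initial data with
\[
\io u_0=m,\qquad\io v_0\le M,\qquad\F(u_0,v_0)\le-K(m,M)
\]
lead to finite-time blowup. Such data exist whenever $m>m_n$.
\end{theo}

\begin{rem}
If $n\ge3$ and $p+q>\frac4{n+2}$, one can take $p_0\ge\frac{2n}{n+2}$ in Theorem~\ref{theo2}. This gives density of blowup data among positive radial data in $L^{p_0}\times W^{1,2}$, as in \cite[Theorem~1.2]{CS12}. Unlike \cite[Theorem~1.1]{CS12}, Theorem~\ref{theo2} does not assert blowup for all data of low energy. We also do not claim that $m_n$ is the optimal mass threshold.
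\end{rem}

The proof of Theorem~\ref{theo2} works with the mean $a(r,t)$ of $u$ over $B_r$, a variant of the mass function of \cite{JL}. We compare $a$ with an exploding subsolution. This is possible as long as $v_t$ is negligible, and we show that it is negligible as long as $a$ decreases in $r$ at a certain rate. To propagate this rate we use an auxiliary function of Friedman-McLeod type \cite{FM}. Such functions were applied to $a$ in the parabolic-elliptic case by Souplet and Winkler \cite{SW}. The obstacle in the parabolic case is the term $\psi(u)\Delta v$. We remove it by passing to
\[
\Lambda(u)+v,\qquad\Lambda'=\frac{1-\phi}{\psi},
\]
a relative of the substitution $ue^{-v}$ which is familiar from models with a non-diffusing signal. The function $\Lambda$ is increasing at large densities because $\phi$ decays.

The proof of Theorem~\ref{theo3} follows the strategy of \cite{W13,CS12,MW} if $n\le4$. For $n\ge5$ we compare the growth of $-\F$ with that of a second functional, in the spirit of the concavity method \cite{Le}. This functional is built from the Lane-Emden profile.

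\section{Preliminaries}\label{section2}
The first lemma is \cite[Lemma~2.1]{CS12}, whose proof does not depend on the dimension. Its last assertion follows from Schauder theory \cite[Chapter~IV]{LSU}.

\begin{lem}\label{local}
For positive radial $(u_0,v_0)\in C^0(\bar\Omega)\times W^{1,\infty}(\Omega)$, problem \eqref{0} has a positive radial classical solution on a maximal interval $(0,\tm)$. If $\tm<\infty$, then $u$ is unbounded. Moreover,
\[
\io u=\io u_0,\qquad\io v\le\max\Big\{\io u_0,\io v_0\Big\},\qquad\frac d{dt}\F(u,v)=-\D(u,v).
\]
If $u_0,v_0\in C^3(\bar\Omega)$ satisfy the boundary conditions, then $u,v\in C^{2,1}(\bar\Omega\times[0,\tm))$.
\end{lem}

We put $r=|x|$ and $\ell=\ell(r):=\ln\frac{eR}r$. The symbol $\asymp$ means comparability up to positive constants. The mean $\bar\varphi(r):=nr^{-n}\int_0^r\rho^{n-1}\varphi(\rho)\,d\rho$ of a radial function satisfies
\begin{equation}\label{mean}
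r\bar\varphi_r=n(\varphi-\bar\varphi),\qquad\Delta\bar\varphi+\frac2r\bar\varphi_r=\frac nr\varphi_r=\overline{\Delta\varphi}.
\end{equation}
For a radial solution we define
\[
a:=\bar u,\qquad b:=-\frac nrv_r .
\]
Then $r^na$ is nondecreasing in $r$ and bounded in terms of the mass. Averaging \eqref{0} gives
\begin{equation}\label{aeq}
a_t=\frac nr\phi(u)u_r+\psi(u)b,\qquad\bar v_t=a-b-\bar v .
\end{equation}

We shall use the classical bounds for the Neumann heat kernel $\cK$ of $\Omega$ (see \cite{EI,Mo}): for $x,y\in\bar\Omega$ and $0<\tau\le1$,
\begin{equation}\label{gauss}
\big(\cK+\sqrt\tau\,|\nabla_x\cK|+\tau|\partial_\tau\cK|\big)(x,y,\tau)\le C\tau^{-n/2}e^{-c|x-y|^2/\tau}.
\end{equation}

\begin{lem}\label{kernel}
Let $\gamma\in[0,n)$ and $\sigma\in[0,1]$. For $r\in(0,R]$ and $0<\tau\le\min\{1,R^2\}$ put $h(y,\tau):=|B_r|^{-1}\int_{B_r}\cK(x,y,\tau)\,dx$ and $\varrho:=\max\{r,\sqrt\tau\}$. Then, with $C$ independent of $r$ and $\tau$,
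\[
\io\Big(|\Delta h|+\varrho^{-\sigma}|y|^{\sigma-1}|\nabla h|\Big)\max\Big\{1,\frac\varrho{|y|}\Big\}^\gamma dy\le\frac C{\varrho\sqrt\tau}.
\]
\end{lem}
\proof We have
\[
\|\nabla h\|_{L^1(\Omega)}\le\frac C{\sqrt\tau},\qquad\|\Delta h\|_{L^1(\Omega)}\le\frac C{\varrho\sqrt\tau},\qquad|\Delta h|\le C\varrho^{-n-2}\ \mbox{ in }B_{\varrho/2}.
\]
The first bound follows from \eqref{gauss} and the symmetry of $\cK$. If $\varrho=\sqrt\tau$, the other two follow from the bound for $\partial_\tau\cK$. If $\varrho=r$, they follow from the bound for $\nabla_x\cK$, since $\Delta h=|B_r|^{-1}\int_{\partial B_r}\frac xr\cdot\nabla_x\cK\,dS(x)$. As $h$ is radial, \eqref{mean} also gives $|\nabla h|\le C|y|\varrho^{-n-2}$ in $B_{\varrho/2}$. Hence $B_{\varrho/2}$ contributes at most $C\varrho^{-2}$ to the integral. On its complement we use the $L^1$ bounds.
\qed

\section{Finite-time blowup: pointwise estimates for decaying diffusion}\label{section3}
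In this section \eqref{growth} holds with $p,q>0$, and $m>0$ is given. We treat two cases together.
\begin{itemize}
\item[(S)] $p+q>\frac2n$. We fix $\alpha\in\big(\frac2{p+q},\min\{n,\frac2q\}\big)$ and $A:=1$.
\item[(C)] The hypotheses of Theorem~\ref{theo2}(ii) hold. We put $\alpha:=n$ and fix $A$ with $m_n<|B_1|A<m$.
\end{itemize}
In both cases $q<\frac2\alpha\le p+q$. We can therefore fix $\kappa$, and then $\lambda\in(0,1)$, such that
\begin{equation}\label{kappa}
q<\kappa<\frac2\alpha\le p+q,\qquad\kappa\lambda<1,\qquad c_*:=\frac{2q}n+q(1-\kappa\lambda)-\kappa>0 .
\end{equation}
We also fix $0<\delta<\min\{1,p,\kappa-q\}$. For $\eta>0$ let
\begin{equation}\label{profile}
A_\eta(r):=A(r^2+\eta)^{-\alpha/2},\qquad U_\eta(r):=A_\eta(r)\Big(1-\frac\alpha n+\frac\alpha n\cdot\frac\eta{r^2+\eta}\Big).
\end{equation}
Then $\overline{U_\eta}=A_\eta$, and
\begin{equation}\label{Ueta}
\frac{\eta A_\eta}{r^2+\eta}\le U_\eta\le A_\eta,\qquad0\le-\frac{U_\eta'}r\le\frac{(\alpha+2)U_\eta}{r^2+\eta}.
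\end{equation}

Let $u_*,v_*\in C^\infty(\bar\Omega)$ be positive, radial, and constant near $0$ and near $\pO$, with $\io u_*=m$. Let $\chi\in C_0^\infty(\Omega)$ be radially nonincreasing and equal to $1$ near $0$, with $\sup_{\eta>0}\io\chi U_\eta<m$. In case (S) this holds if the support of $\chi$ is small. In case (C) it holds because $\int_{\R^n}U_\eta=|B_1|A$. For $\eps\in(0,1)$ we take the initial data
\begin{equation}\label{data}
u_0:=c_\eps u_*+\chi U_\eps,\qquad v_0:=v_*+z_\eps,
\end{equation}
where $c_\eps:=1-\frac1m\io\chi U_\eps$ and
\[
-\Delta z_\eps=\chi U_\eps-\frac1{|\Omega|}\io\chi U_\eps\ \mbox{ in }\Omega,\qquad z_\eps=0\ \mbox{ on }\pO .
\]
The right-hand side is radially nonincreasing and has mean zero, so $z_\eps\ge0$ and $\partial_\nu z_\eps=0$. Thus the data are smooth and positive, satisfy the boundary conditions, and have $\io u_0=m$. The norms $\|v_0\|_{L^1(\Omega)}$ and $\|u_0+\Delta v_0\|_{L^\infty(\Omega)}$ are bounded independently of $\eps$. We fix $r_0\in(0,\frac R2)$ so small that in $B_{2r_0}$ the functions $u_*,v_*,\chi$ are constant and $c_\eps u_*\ge4r_0$ for all $\eps$.

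Finally, let $\omega:=\min\{q,\frac2{\alpha+2}\}$, and let $\eta(t)$ solve
\begin{equation}\label{eta}
\eta'=-\eta^{1-\alpha\omega/4},\qquad\eta(0)=\eps .
\end{equation}
It reaches zero at the time $T_\eps:=\frac4{\alpha\omega}\eps^{\alpha\omega/4}$, which tends to $0$ with $\eps$. The aim of this section is the following result.

\begin{lem}\label{main}
For all small $\eps$, the solution with initial data \eqref{data} satisfies $\tm\le T_\eps$, and $u\le Cr^{-2/\kappa}$ in $(0,R]\times[0,\tm)$.
\end{lem}

We prove it at the end of the section by a continuity argument. Define the following functions of $(r,a)$:
\[
X:=r^2a^\kappa,\qquad E:=(1+X)^{-\lambda},\qquad Z:=ra(1+a)^{-p-1},\qquad D:=aX+Z .
\]
In Lemmata~\ref{rough}--\ref{barrier} we assume that $T<\min\{\tm,T_\eps\}$ and
\begin{equation}\label{boot}
u\le B^*:=a\sqrt E+(K+3)Z\qquad\mbox{in }[0,R]\times[0,T].
\end{equation}
The number $K\ge1$ will be fixed after Lemma~\ref{lower}. All estimates refer to $t\in[0,T]$. The constants $c,C>0$ and the smallness conditions on $\eps$ may depend on $K$ and on the quantities fixed above, but not on $\eps$ or $T$.

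\begin{lem}\label{rough}
We have $u\le Ca$, $a\ge c$ and $X\le C$. Moreover, $a(\rho,t)\le Ca(r,t)$ for $r\le\rho$.
\end{lem}
\proof By \eqref{boot} and \eqref{mean}, $u\le Ca$ and $a_r\le Ca$. As $a(R,t)=m/|\Omega|$, only the bound for $X$ remains. If $n\kappa\le2$, it follows from $a\le Cr^{-n}$. If $n\kappa>2$, we use
\[
\frac{rX_r}X=2+n\kappa\frac{u-a}a\le2-n\kappa\big(1-(1+X)^{-\lambda/2}\big)+C(1+a)^{-p-1},
\]
where $X$ is regarded as a function of $(r,t)$. The right-hand side is negative for large $X$, because $a^\kappa\ge X/R^2$. Since $X=0$ at $r=0$, the claim follows.
\qed

Next we show that the second equation is almost elliptic where $a$ is large.

\begin{lem}\label{static}
For small $\eps$ we have $|a-b|\le C\ell a^{1-\delta}$.
\end{lem}
\proof Let $\sigma:=1-\frac{q+\delta}\kappa\in(0,1)$, $\Phi(s):=\int_0^s\phi$, and
\[
S(t):=\max_{[0,R]\times[0,t]}\frac{r^\sigma|b|}a .
\]
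Lemma~\ref{rough} gives $r^2a^{q+\delta}\le Cr^{2\sigma}$. Hence, up to time $t$,
\begin{equation}\label{flux}
\Phi(u)\le Ca^{1-\delta},\qquad(1+\psi(u))|v_r|\le CS(t)r^{\sigma-1}a^{1-\delta}.
\end{equation}
Suppose for the moment that
\begin{equation}\label{S}
S(t)t^{\sigma/2}\le1 .
\end{equation}

We first claim that $a(\varrho,s)\le Ca(\varrho,t)$ if $0\le t-s\le\varrho^2\le R^2$. This is clear for $\varrho\ge R/2$. Otherwise let $\zeta$ be a standard cutoff function with $\zeta=1$ in $B_\varrho$ and support in $B_{2\varrho}$. By Lemma~\ref{rough}, $\io u\zeta\asymp\varrho^na(\varrho,\cdot)$. Thus \eqref{flux} yields
\[
\Big|\frac d{ds}\io u\zeta\Big|=\Big|\io\big(\Phi(u)\Delta\zeta+\psi(u)\nabla v\cdot\nabla\zeta\big)\Big|\le C\big(\varrho^{-2}+S(t)\varrho^{\sigma-2}\big)\io u\zeta .
\]
Since $(t-s)\varrho^{\sigma-2}\le t^{\sigma/2}$, the claim follows from \eqref{S} and Gronwall's lemma.

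Now fix $r\in(0,R]$, and let $h$ and $\varrho$ be as in Lemma~\ref{kernel}. The claim, Lemma~\ref{rough} and the monotonicity of $r^na$ imply
\begin{equation}\label{past}
a(|y|,t-\tau)\le C\max\Big\{1,\frac\varrho{|y|}\Big\}^na(r,t),\qquad y\in\Omega,\quad0<\tau\le t .
\end{equation}
With $u,v$ taken at time $s$ and $h$ at time $t-s$, the equations \eqref{0} give
\begin{align*}
\frac d{ds}\io(u+\Delta v)h&=\io u_th+\io(v_t-\Delta v-u)\Delta h\\
&=\io\Big(\Phi(u)\Delta h+(1+\psi(u))\nabla v\cdot\nabla h\Big).
\end{align*}
The integral on the left is bounded at $s=0$ and tends to $(a-b)(r,t)$ as $s\to t$. We integrate in $s$ and use \eqref{flux}, \eqref{past} and Lemma~\ref{kernel} with $\gamma=n(1-\delta)$. At the point $(r,t)$ this gives
\[
|a-b|\le C+Ca^{1-\delta}\int_0^t\frac{1+S(t)\varrho^\sigma}{\varrho\sqrt\tau}\,d\tau\le Ca^{1-\delta}\big(\ell+S(t)t^{\sigma/2}\big).
\]
So \eqref{S} implies the asserted estimate up to time $t$, and therefore $S(t)\le C_1$ with a constant $C_1$. If $\eps$ is so small that $C_1T_\eps^{\sigma/2}<1$, then \eqref{S} holds on all of $[0,T]$ by the continuity of $S$.
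\qed

This is enough for a comparison from below. The logarithmic loss is absorbed by giving the subsolution a corner at the origin.

\begin{lem}\label{lower}
For small $\eps$ we have $a(r,t)\ge(r_0/R)^nA_{\eta(t)}(r)$.
\end{lem}
\proof Fix $\vartheta\in C^2([0,R])$ with $\vartheta<4r_0$, such that $\vartheta(r)=2r_0+r$ on $[0,r_0]$ and $\vartheta\le-A(2r_0)^{-\alpha}$ on $[2r_0,R]$. Let
\[
\underline a:=A_{\eta(t)}+\vartheta-\mu t,
\]
where $\mu>0$ is chosen below and $\eps$ is so small that $\mu T_\eps\le r_0$. It suffices to prove $a>\underline a$, because then $a\ge A_{\eta(t)}$ on $[0,r_0]$, and $r^na$ is nondecreasing.

The inequality $a>\underline a$ holds for $t=0$ and for $r\ge2r_0$. Suppose that it fails for the first time at $(r,t)$. Then $r>0$, because $(a-\underline a)_r(0,t)=-1$. At this point $a=\underline a$, $a_r=\underline a_r$, $a_{rr}\ge\underline a_{rr}$ and $a_t\le\underline a_t$. Put $\eta=\eta(t)$ and $y:=r^2+\eta$. By \eqref{mean} and \eqref{aeq}, we have $u=U_\eta+\vartheta+\frac rn\vartheta'-\mu t$ and
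\begin{equation}\label{touch}
\frac{\alpha|\eta'|}{2y}A_\eta-\mu\ge\phi(u)\Big(\frac nrU_\eta'+\vartheta''+\frac{n+1}r\vartheta'\Big)+\psi(u)b .
\end{equation}

We first exclude small values of $y$, with a threshold independent of $\mu$. For $r\le r_0$ we have $U_\eta+r_0\le u\le U_\eta+C$ and $A_\eta\le a\le A_\eta+C$. By \eqref{Ueta},
\[
\frac{n\phi(u)|U_\eta'|}{r\,a\psi(u)}\le\frac{n(\alpha+2)}{ya}\cdot\frac{u\phi(u)}{\psi(u)} .
\]
In case (S), $u\asymp a\asymp y^{-\alpha/2}$, so the right-hand side is at most $Cy^{\alpha(p+q)/2-1}$, which tends to $0$ with $y$. In case (C), $u\phi(u)/\psi(u)=(1+u)^{1-2/n}\le(a+C)^{1-2/n}$, so its upper limit as $y\to0$ is at most $n(n+2)A^{-2/n}<1$. In both cases it is at most $1-2c_1$ for small $y$, with some $c_1>0$.

If $|a-b|>c_1a$, then Lemma~\ref{static} gives $a\le C\ell^{1/\delta}$. In that event $\psi(u)|a-b|/\phi(u)$ is bounded by a constant times a power of $\ell$, hence by $1/r$ for small $y$. So in any event
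\[
\psi(u)b\ge(1-c_1)a\psi(u)-\frac{\phi(u)}r .
\]
Now \eqref{touch}, \eqref{Ueta} and the choice of $\omega$ yield
\[
\frac\alpha2|\eta'|\ge c_1y\psi(u)\ge cyu^\omega\ge c\eta^\omega y^{1-\omega(\alpha+2)/2}\ge c\eta^{1-\alpha\omega/2}.
\]
This contradicts \eqref{eta} when $y$ is small.

Hence $r\ge c$ for small $\eps$. Then all terms in \eqref{touch} other than $\mu$ are bounded independently of $\mu$ and $\eps$. A large choice of $\mu$ gives a contradiction.
\qed

Choose $s_0\ge1$ with $\phi\le\frac12$ on $[s_0,\infty)$, and $\Lambda\in C^2([0,\infty))$ such that
\begin{equation}\label{Lambda}
\Lambda'>0\ \mbox{ on }[0,\infty),\qquad\Lambda'\psi=1-\phi\ \mbox{ on }[s_0,\infty).
\end{equation}
By \eqref{growth}, $\Lambda'(s)\asymp(1+s)^{-q}$ and $|\Lambda''(s)|\le C(1+s)^{-q-1}$. We now fix $K$ so large that, for all small $\eps$,
\begin{align}
aE+KZ&>u_0&&\mbox{for }t=0,\ r\in(0,R],\label{K1}\\
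aE+KZ&\ge2s_0&&\mbox{whenever }a\ge(r_0/R)^nA_\eps(r).\label{K2}
\end{align}
Let us check that this is possible. For $t=0$ and $r\le r_0$,
\[
a-u_0=\frac{\alpha r^2A_\eps}{n(r^2+\eps)},\qquad a-aE\le aX\le\frac{Cr^2A_\eps}{(r^2+\eps)^{\alpha\kappa/2}} .
\]
Since $\alpha\kappa<2$, we get $u_0\le aE$ when $r^2+\eps$ is small. For the other values of $r$ we have $u_0\le C$ and $Z\ge c$. As to \eqref{K2}, $\kappa\lambda<1$ implies $aE\ge2s_0$ for all large $a$. For the other values of $a$, the condition in \eqref{K2} forces $r\ge c$ and $a\ge c$, hence $Z\ge c$. None of these constants depends on $K$.

The main step is to improve \eqref{boot}.

\begin{lem}\label{barrier}
For small $\eps$ we have $u<B^*$ in $(0,R]\times[0,T]$.
\end{lem}
\proof Let $\xi\in C^2([0,R])$ satisfy $0\le\xi\le1$ and $\xi=0$ on $[0,r_0]$, and let $\mu>0$. Both are chosen in Step~4, and $\eps$ is then taken so small that $\mu T_\eps\le1$. Put
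\[
B:=aE+(K+\xi(r)+\mu t)Z,\qquad V:=(v-\bar v)-(v_0-\bar v_0),
\]
\[
J:=\Lambda(u)-\Lambda(B)+V .
\]
The constants in Steps~1--3 do not depend on $\xi$ or $\mu$. By Lemma~\ref{rough},
\begin{equation}\label{gap}
B\asymp a,\qquad Z\asymp ra^{-p},\qquad D\le Ca,\qquad B^*-B\ge cD .
\end{equation}
For $\theta\in(0,1)$ we have $D\ge(aX)^{1-\theta}Z^\theta\ge c\,aX\,r^{-\theta}a^{-\theta(1+\kappa+p)}$. Taking $\theta$ small, we see that for each $\gamma>0$
\begin{equation}\label{log}
\frac{\ell a^{-\gamma}\cdot aX}D\to0\qquad\mbox{as }a\to\infty,\mbox{ uniformly in }r .
\end{equation}

{\it Step 1: the size of $V$.} We have $\bar v-v=\frac1nr^{-n}\int_0^r\rho^{n+1}b\,d\rho$. Lemma~\ref{static} gives $|b|\le C\ell a$, and Lemma~\ref{lower} gives $a(r,0)\le CA_\eps(r)\le Ca(r,t)$. As $r^na$ is nondecreasing, it follows that
\begin{equation}\label{V}
|v-\bar v|+|V|+r|V_r|\le Cr^2\ell a .
\end{equation}
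Since $\kappa>q$, \eqref{log} shows that $a^q(|V|+r|V_r|)/D$ is small where $a$ is large.

Given $a_1>0$, Lemma~\ref{lower} provides $r'\in(0,R)$ such that $a\le a_1$ implies $r\ge r'$ for small $\eps$. On $[r',R]$ the function $\varphi:=\bar v-\bar v_0$ satisfies $|\varphi|\le C(r')t$ by \eqref{aeq}, and $|\varphi_{rr}|\le C(r')$ by \eqref{mean} and \eqref{V}. Interpolation gives $|V|=\frac rn|\varphi_r|\le C(r')\sqrt{T_\eps}$ there. Altogether,
\begin{equation}\label{Vsmall}
\sup_{(0,R]\times[0,T]}\frac{a^q|V|}D\to0\qquad\mbox{as }\eps\to0 .
\end{equation}
Since $\Lambda'\asymp a^{-q}$ on $[\frac B2,2B]$, we infer for small $\eps$ that
\begin{equation}\label{uB}
J\le0\ \Rightarrow\ u\le B+Ca^q|V|<B^*,\qquad J=0\ \Rightarrow\ |u-B|\le Ca^q|V|\le\frac B2 .
\end{equation}
It thus suffices to prove $J<0$ for $r>0$.

The function $J/r$ extends continuously to $[0,R]\times[0,T]$. It is negative at $r=0$, because $u-a$, $aE-a$ and $V$ vanish there to second order. It is negative at $t=0$ by \eqref{K1}. Suppose that it vanishes for the first time at $(r,t)$. At this point $u\ge s_0$, by \eqref{uB}, \eqref{K2} and Lemma~\ref{lower}. With $\cL:=\partial_t-\phi(u)\Delta$, we have
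\begin{equation}\label{max}
J_r=0\ \mbox{ and }\ \cL J\ge0\quad\mbox{if }r<R,\qquad J_r\ge0\quad\mbox{if }r=R .
\end{equation}

{\it Step 2: the equation for $J$.} We write $\phi,\psi,\phi',\psi'$ for the values at $u$. Subscripts of $B$ denote partial derivatives with respect to $(r,a)$, and $B':=B_r+B_aa_r$. By \eqref{Lambda}, the terms containing $\Delta v$ cancel in
\[
\cL(\Lambda(u)+v)=\big(\Lambda'(u)\phi'-\phi\Lambda''(u)\big)u_r^2+\Lambda'(u)\psi'\frac bn\,ru_r+u-v .
\]
From \eqref{mean} and \eqref{aeq} we obtain
\begin{align*}
\cL a&=\psi b+\frac{2n\phi}{r^2}(u-a),\\
\cL\bar v&=a-\bar v-\Lambda'(u)\psi b+\frac{2n\phi}{r^2}(v-\bar v),\\
\cL(v_0-\bar v_0)&=-\phi\,\big(\Delta v_0-\overline{\Delta v_0}\big)-\frac{2n\phi}{r^2}(v_0-\bar v_0).
\end{align*}
Therefore
\begin{equation}\label{LJ}
\cL J=-\mu\Lambda'(B)Z+I_1+I_2+I_3,
\end{equation}
where
\begin{align*}
I_1&:=\Lambda'(u)\psi'\frac bn\,ru_r+\psi b\,\big(\Lambda'(u)-\Lambda'(B)B_a\big)+u-a,\\
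I_2&:=\phi\Lambda'(B)\Big(B_{rr}+\frac{n-1}rB_r-\frac{2n}{r^2}B_a(u-a)\Big)-\frac{2n\phi}{r^2}V,\\
I_3&:=\big(\Lambda'(u)\phi'-\phi\Lambda''(u)\big)u_r^2+\phi\Lambda''(B)B'^2+\phi\Lambda'(B)\big(2B_{ra}a_r+B_{aa}a_r^2\big)\\
&\qquad-(v-\bar v)+\phi\,\big(\Delta v_0-\overline{\Delta v_0}\big).
\end{align*}

{\it Step 3: small $r$.} In this step $r\le r_0$, and $o(\cdot)$ refers to the limit $r+\eps\to0$, uniformly in everything else. In this limit $a\to\infty$ by Lemma~\ref{lower}. We show that $\cL J\le-c\Gamma+o(\Gamma)$, where
\[
\Gamma:=aX+\frac{a^{-2p-q}}r .
\]
The geometric mean of the two summands is at least $cr^{-1/2}Z$. Together with \eqref{log} and $\kappa<p+q$, this gives, for each $\gamma>0$,
\begin{equation}\label{err}
\ell Z=o(\Gamma),\qquad D=O(\Gamma),\qquad\ell a^{-\gamma}D=o(\Gamma),\qquad a^{-p-q-1}\frac{D^2}{r^2}=o(\Gamma).
\end{equation}
The function $B-a$ is $O(D)$, and so are its first and second derivatives with respect to $r\partial_r$ and $a\partial_a$. Using \eqref{uB}, \eqref{Vsmall}, \eqref{mean}, and then $J_r=0$ and \eqref{V}, we find
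\begin{equation}\label{sizes}
u-B=o(D),\qquad|u-a|+r|a_r|+r|B'|=O(D),\qquad ru_r=rB'+o(D).
\end{equation}

By \eqref{sizes}, the first line of $I_3$ is $O(a^{-p-q-1}D^2/r^2)$. By \eqref{V}, $v-\bar v=O(\ell a^{-\kappa}D)$. Moreover,
\[
0\le\Delta v_0-\overline{\Delta v_0}=A_\eps-U_\eps\le Cr^2A_\eps^{1+2/\alpha}\le Cr^2a^{1+p+q},
\]
so the last term of $I_3$ is $O(a^{q-\kappa}\cdot aX)$. Hence $I_3=o(\Gamma)$.

In $I_2$ we insert
\[
-V=\Lambda'(B)(u-B)+O(a^{-q-1}D^2),\qquad B_a(u-a)=u-a+O(D^2/a).
\]
With $a$ held fixed in the differentiation, this gives
\[
I_2=\phi\Lambda'(B)\Big(\partial_r^2+\frac{n-1}r\partial_r-\frac{2n}{r^2}\Big)(B-a)+o(\Gamma).
\]
The operator in brackets annihilates $r^2$, so it maps $a(E-1)$ to a term of order $aX^2/r^2\le D^2/(ar^2)$. It maps $r$ to $-(n+1)/r$. Consequently,
\begin{equation}\label{I2}
I_2\le-c\,\frac{a^{-2p-q}}r+o(\Gamma).
\end{equation}

We turn to $I_1$. By \eqref{growth}, \eqref{Lambda} and \eqref{sizes},
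\[
\Lambda'(u)\psi'=\frac{q+o(1)}{aE},\qquad\psi\,\big(\Lambda'(u)-\Lambda'(B)B_a\big)=1-B_a+o(D/a).
\]
Also $b/a=1+O(\ell a^{-\delta})$ by Lemma~\ref{static}. In view of \eqref{err},
\[
I_1=\frac q{nE}\,rB'+a(1-B_a)+u-a+o(\Gamma).
\]
Let $Y:=\frac{\lambda X}{1+X}$. Up to errors $O(Z)+o(D)$ we have
\[
u-a=-a(1-E),\quad aB_a=aE(1-\kappa Y),\quad rB'=-aE\big(2Y+n(1-\kappa Y)(1-E)\big).
\]
Thus
\[
I_1=a\Big(\kappa EY-\frac{2q}nY-q(1-\kappa Y)(1-E)\Big)+o(\Gamma).
\]
Here $E\le1$, $Y\le\lambda$, and $\frac1E-1\ge\lambda\ln(1+X)\ge Y$. So \eqref{kappa} and $X\le C$ imply
\[
I_1\le-c_*aEY+o(\Gamma)\le-c\,aX+o(\Gamma).
\]
Adding \eqref{I2}, we get $\cL J<0$ if $r+\eps$ is small, in contradiction to \eqref{max}. Hence $r\ge r_1$ for small $\eps$, with $r_1>0$ independent of $\xi$ and $\mu$.

{\it Step 4: $r\ge r_1$.} Now $a,u,B,Z\asymp1$, and $b$, $a_r$, $v-\bar v$, $V$, $V_r$ and $\Delta v_0-\overline{\Delta v_0}$ are bounded. If $r=R$, then $u_r=0$ and
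\[
J_r=-\Lambda'(B)B'+V_r\le C-c\xi'(R)
\]
whenever $\xi'(R)\ge0$. We fix $\xi$ with $\xi'(R)$ so large that this is negative. If $r<R$, then $J_r=0$ bounds $u_r$. So \eqref{LJ} gives $\cL J\le C(\xi)-c\mu$, and we fix $\mu$ so that this is negative. Both cases contradict \eqref{max}.
\qed

{\bf Proof of Lemma~\ref{main}.}\quad Let $T_*:=\min\{\tm,T_\eps\}$. The function $(u-B^*)/r$ extends continuously to $[0,R]\times[0,T_*)$. It is negative at $r=0$, and at $t=0$ by \eqref{K1}. By Lemma~\ref{barrier} there is no first time at which it vanishes. Hence \eqref{boot} holds for all $T<T_*$. Lemma~\ref{lower} now gives $u(0,t)=a(0,t)\ge c\,\eta(t)^{-\alpha/2}$ on $[0,T_*)$, which excludes $\tm>T_\eps$. The upper bound for $u$ follows from Lemma~\ref{rough}.
\qed

\section{Finite-time blowup: estimates for the Liapunov functional in the critical case}\label{section4}
In this section $n\ge2$, and \eqref{proto} holds with $p\le0$ and $p+q=\frac2n$. The notation introduced in Section~\ref{section3} is not used here. We put
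\[
\gamma:=2-\frac2n,\qquad\theta:=\frac{n+2}{n+4},\qquad H(s):=\int_0^s\frac{\sigma\phi(\sigma)}{\psi(\sigma)}\,d\sigma=\frac{(1+s)^\gamma-1}\gamma .
\]
Note that $\frac12<\theta<1$ and $n\theta>n-4$. Since $\phi\ge1$,
\begin{equation}\label{H}
\max\Big\{s^\gamma,\frac{s^2}{\psi(s)}\Big\}\le s(1+s)^{\gamma-1}\le\gamma H(s).
\end{equation}
If $n=2$, then $G(s)=s\ln s-s+1$. If $n\ge3$, then $G''(s)=s^{-2/n}+O(s^{-1-2/n})$ for large $s$, so that
\begin{equation}\label{G}
(n-2)G(s)=nH(s)+O(1+s).
\end{equation}

Let $\cS$ be the set of positive radial $(u,v)\in C^1(\bar\Omega)\times C^2(\bar\Omega)$ with $\partial_\nu v=0$, $\io u=m$ and $\io v\le M$. Constants may depend on $n,p,R,m,M$ only. For $(u,v)\in\cS$ we write $\E:=-\F(u,v)$, $d:=1+\D(u,v)$, and
\[
f:=\Delta v-v+u,\qquad g:=\frac{\phi(u)}{\sqrt{\psi(u)}}u_r-\sqrt{\psi(u)}\,v_r,\qquad w(r):=\int_0^r\rho^{n-1}u\,d\rho .
\]
Then $\D=\io f^2+\io g^2$ and
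\begin{equation}\label{Hr}
H(u)_r=uv_r+\frac u{\sqrt{\psi(u)}}\,g .
\end{equation}

We split $v=\tilde v+\hat v$, where $-\Delta\tilde v+\tilde v=u$ and $\partial_\nu\tilde v=0$. As $\tilde v\ge0$ and $\io\tilde v=m$, integration in $r$ gives
\begin{equation}\label{tilde}
|\tilde v_r|\le Cr^{1-n},\qquad\tilde v\le\begin{cases}C\ell,&n=2,\\Cr^{2-n},&n\ge3,\end{cases}\qquad|r^{n-1}\tilde v_r+w|\le Cr .
\end{equation}
Moreover, $\|\hat v\|_{W^{2,2}(\Omega)}\le C\sqrt d$ and $\|\hat v\|_{L^1(\Omega)}\le C$. The Gagliardo-Nirenberg and Cauchy-Schwarz inequalities therefore yield
\begin{equation}\label{hat}
\|\hat v\|_{W^{1,2}(\Omega)}^2\le Cd^\theta,\qquad|r^{n-1}\hat v_r|\le Cr^{n/2}\sqrt d .
\end{equation}
Since $\tilde v$ minimizes $\F(u,\cdot)$, we also have
\begin{equation}\label{Ebound}
\E\le-\F(u,\tilde v)=\frac12\|\tilde v\|_{W^{1,2}(\Omega)}^2-\io G(u).
\end{equation}
For $n\ge3$ let $\cA\varphi:=r\varphi_r+(n-2)\varphi$, so that $(\cA\varphi)_r=r\Delta\varphi$, and put
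\[
\cP^2:=\io(\cA\tilde v)^2+\io\frac{r^2u^2}{\psi(u)} .
\]

\begin{lem}\label{poho}
If $n\ge3$, then all $(u,v)\in\cS$ satisfy
\begin{equation}\label{P}
(n-2)\E+\io v^2\le\big(\cP+Cd^{\theta/2}\big)\sqrt d,
\end{equation}
\begin{equation}\label{point}
\big(r^n(1+u)\big)^\gamma\le C(1+r^nd),\qquad\frac{r^2u^2}{\psi(u)}\le Cu\,\big(r^{4-n}+d^\theta\big).
\end{equation}
\end{lem}
\proof We multiply \eqref{Hr} by $r$, integrate over $\Omega$ and use $u=f-\Delta v+v$. This gives the Pohozaev identity
\begin{multline*}
\frac{n-2}2\io|\nabla v|^2+\frac n2\io v^2-n\io H(u)+R\int_{\pO}H(u)\\
=\io frv_r+\io\frac{ru}{\sqrt{\psi(u)}}\,g+\frac R2\int_{\pO}v^2 .
\end{multline*}
Since $\E=\frac12\|v\|_{W^{1,2}(\Omega)}^2+\io fv-\io G(u)$, we infer from \eqref{G} that
\[
(n-2)\E+\io v^2\le\io f\cA v+\io\frac{ru}{\sqrt{\psi(u)}}\,g+\frac R2\int_{\pO}v^2+C .
\]
By \eqref{tilde} and \eqref{hat}, $\io(\cA\hat v)^2+\int_{\pO}v^2\le Cd^\theta$. This proves \eqref{P}.

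Next, \eqref{Hr} and \eqref{H} give $|(\sqrt{H(u)})_r|\le C(u^{1/n}|v_r|+|g|)$. On $(\frac r2,r)$ we have $|v_r|\le Cr^{1-n}(1+r^nd)^{1/2}$. The mass bound shows that $\int_{r/2}^ru^{1/n}d\rho\le C$, and that $H(u)\le Cr^{2-2n}$ at some point of this interval. Also $\int_{r/2}^r|g|\,d\rho\le Cr^{1-n/2}\sqrt d$. Integrating, we get $r^{2n-2}H(u)\le C(1+r^nd)$, which is the first part of \eqref{point}. As $\frac{\gamma-1}\gamma<\theta$, it implies together with \eqref{H} that $r^2u^2/\psi(u)\le Cur^{4-n}(1+r^nd)^\theta$. The second part follows because $n\theta>n-4$.
\qed

In low dimensions the Liapunov functional is controlled by the dissipation rate alone.

\begin{lem}\label{low}
If $n\in\{2,3,4\}$, then $\E\le Cd^{(1+\theta)/2}$ on $\cS$.
\end{lem}
\proof Let $n\in\{3,4\}$. By \eqref{tilde}, $|\cA\tilde v|\le Cr^{2-n}$. An integration by parts then shows that
\[
\io(\cA\tilde v)^2\le C\int_0^Rr^{n-3}|\cA\tilde v|\,dr\le C+C\io|\Delta\tilde v|\le C .
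\]
So $\cP^2\le Cd^\theta$ by \eqref{point}, and \eqref{P} gives the claim.

Let $n=2$. Then $H(u)=u$, $\psi(u)\ge u$ and $|rv_r+w|\le Cr\sqrt d$. Multiplying \eqref{Hr} by $r^2$ and integrating over $(0,r)$, we find
\[
0\le r^2u\le2w-\frac{w^2}2+Cr\sqrt d .
\]
Thus $P(w):=\frac{w^2}2-2w\le C\min\{1,r\sqrt d\}$. We apply $u\ln u\ge u\ln y-y$ with $y=|P(w)|/r^2$, which is positive for all but at most one $r\in(0,R]$. Since $ru=w_r$, we obtain
\[
\int_0^Rru\ln u\,dr\ge\int_0^{m/2\pi}\ln|P(s)|\,ds+\int_0^R\frac{2w-|P(w)|}r\,dr-C .
\]
The first integral on the right is finite. Hence \eqref{Ebound} and \eqref{tilde} yield
\[
\frac\E{2\pi}\le\int_0^R\Big(\frac{w^2}{2r}-ru\ln u\Big)dr+C\le\int_0^R\frac{P(w)+|P(w)|}r\,dr+C\le C(1+\ln d),
\]
which implies the claim.
\qed

From now on let $n\ge5$. Let $\Theta$ be the regular radial solution of the Lane-Emden equation
\begin{equation}\label{LE}
-\Delta\Theta=\Big(\frac{n-2}n\Theta\Big)^{\frac n{n-2}}
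\end{equation}
with $\Theta(0)=1$. The exponent is Sobolev subcritical, so $\Theta$ has a first zero $R_*$ (see \cite{QS}). Let $U:=-\Delta\Theta$ in $B_{R_*}$ and $U:=0$ outside. Let $V$ be the Newtonian potential of $U$ in $\R^n$, and let $W(r):=\int_0^r\rho^{n-1}U\,d\rho$.

We have $(r^{n-2}V)_r=r^{n-3}\cA V$ and $\cA V=\int_r^\infty\rho U\,d\rho$. Hence $r^{n-2}V$ and $W$ are strictly increasing on $[0,R_*]$ and constant afterwards. Put $\iota:=1$ if $p=0$ and $\iota:=0$ if $p<0$. We define continuous, nonnegative, compactly supported functions $j_1,j_2$ on $[0,\infty)$ by
\begin{equation}\label{j}
j_1(r^{n-2}V)=r^{n-2}\cA V,\qquad j_2(W)=\iota\,r^{n-2}U^{\gamma-1}\qquad\mbox{for }r\ge0,
\end{equation}
and by zero for all other arguments. Near $s=0$ we have $j_1(s)\asymp s$ and $j_2(s)\asymp\iota s^{\gamma-1}$. With $J_i(s):=\int_0^sj_i$, we set
\begin{align*}
\cN&:=\io r^{4-2n}\Big(J_1(r^{n-2}v)+J_2(w)\Big),\\
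\cQ^2&:=\io r^{4-2n}\Big(j_1(r^{n-2}v)^2+r^2\psi(u)j_2(w)^2\Big).
\end{align*}
Along a solution, $v_t=f$ and $w_t=r^{n-1}\sqrt{\psi(u)}\,g$. Therefore
\begin{equation}\label{Nt}
\frac d{dt}\cN\le\cQ\sqrt\D .
\end{equation}
If $\iota=1$, then $\psi(u)\le u^{2/n}$ and $J_2(w)\asymp w^\gamma$. So for either value of $\iota$, Jensen's inequality gives
\begin{equation}\label{ann}
\int_{B_\rho\setminus B_{\rho/2}}r^{4-2n}\Big(J_2(w)+r^2\psi(u)j_2(w)^2\Big)\le C\iota\,\rho^{4-n}w(\rho)^\gamma,\qquad0<\rho\le R .
\end{equation}
We sum over $\rho=2^{-i}R$ and use that $w$ is nondecreasing and $j_1^2\le CJ_1$. This yields
\begin{equation}\label{QN}
\cQ^2\le C(\cN+1).
\end{equation}
The purpose of the definition \eqref{j} is to obtain a factor smaller than $1$ in the second alternative below.

\begin{lem}\label{high}
Let $n\ge5$. There are $\delta\in(0,1)$ and $K>0$ such that every $(u,v)\in\cS$ with $\E\ge K$ satisfies one of the following:
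\begin{enumerate}
\item[(i)] $\D\ge(\E+\cN)^{1+\delta}$;
\item[(ii)] $\E^2\le\cN\D$ and $\E\cQ\le\frac{n-3}{n-2}\,\cN\sqrt\D$.
\end{enumerate}
\end{lem}
\proof Fix $\delta\in(0,1)$ with $\theta\frac{1+\delta}{1-\delta}<1$. Consider a sequence in $\cS$ along which $\E\to\infty$ and (i) fails. It suffices to show that (ii) holds along a subsequence. We omit the index.

Define $L>0$ by $\|\tilde v\|_{W^{1,2}(\Omega)}^2=L^{2-n}$. By \eqref{Ebound} and \eqref{G}, we have $L\to0$ and $\io(1+u)^\gamma\le CL^{2-n}$. On $B_{R/L}$ put
\[
u_L(x):=L^nu(Lx),\qquad v_L(x):=L^{n-2}v(Lx),\qquad w_L(r):=w(Lr),
\]
and rescale $\tilde v$ and $\hat v$ like $v$. All rescaled integrands are extended by zero to $\R^n$.

{\it Step 1: bounds.} The functions $u_L$ are bounded in $L^1\cap L^\gamma$, so $w_L^\gamma\le C\min\{1,r^{n-2}\}$. Moreover,
\[
\|\nabla\tilde v_L\|_{L^2}^2+L^2\|\tilde v_L\|_{L^2}^2=1,\qquad\tilde v_L+r|\nabla\tilde v_L|\le Cr^{2-n},\qquad-\Delta\tilde v_L=u_L-L^2\tilde v_L .
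\]
Thus $\tilde v_L$ is bounded in $W^{2,\gamma}_{loc}(\R^n)$. This space embeds compactly into $W^{1,2}_{loc}(\R^n)$ because $\gamma>\frac{2n}{n+2}$. Also $r^{2-n}$ is square integrable at infinity because $n\ge5$. Hence, along a subsequence,
\begin{equation}\label{conv}
\tilde v_L\to V_\infty,\quad\nabla\tilde v_L\to\nabla V_\infty,\quad\cA\tilde v_L\to\cA V_\infty\quad\mbox{in }L^2(\R^n),
\end{equation}
where $\|\nabla V_\infty\|_{L^2}=1$.

By \eqref{H} and \eqref{point}, for all $\rho>0$,
\begin{equation}\label{tails}
\int_{\Omega\cap B_{\rho L}}\frac{r^2u^2}{\psi(u)}\le C\rho^2L^{4-n},\qquad\int_{\Omega\setminus B_{\rho L}}\frac{r^2u^2}{\psi(u)}\le C(\rho L)^{4-n}+Cd^\theta .
\end{equation}
Let $\Sigma:=L^{4-n}+d^\theta$. From \eqref{conv}, \eqref{tails}, \eqref{hat}, \eqref{ann} and $J_1(s)\le Cs^2$ we get $\cP^2+\cN\le C\Sigma$. Since (i) fails, \eqref{P} implies $d\le C(\sqrt{\Sigma d}+\Sigma)^{1+\delta}$, and so $d\le C\Sigma^{\frac{1+\delta}{1-\delta}}$. By the choice of $\delta$, $d^\theta=o(\Sigma)$. As $n\theta>n-4$, we conclude that
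\begin{equation}\label{small}
L^{n-4}d^\theta\to0,\qquad L^nd\to0 .
\end{equation}
In particular, $\hat v_L$ and $\nabla\hat v_L$ tend to $0$ in $L^2(\R^n)$ by \eqref{hat}.

{\it Step 2: the limit.} By \eqref{point} and \eqref{small}, $u_L$ is locally uniformly bounded in $(0,\infty)$. Rescaling \eqref{Hr} and using \eqref{H} and \eqref{small}, we obtain
\[
\frac1\gamma\big((L^n+u_L)^\gamma\big)_r-u_L(v_L)_r\to0\qquad\mbox{in }L^2_{loc}((0,\infty)).
\]
So, along a further subsequence, $u_L\to U_\infty$ locally uniformly in $(0,\infty)$ and weakly in $L^\gamma(\R^n)$. The limit satisfies
\[
-\Delta V_\infty=U_\infty\ \mbox{ in }\R^n,\qquad\frac1\gamma(U_\infty^\gamma)_r=U_\infty(V_\infty)_r\ \mbox{ in }(0,\infty).
\]
As $V_\infty\not\equiv0$ decays at infinity, it is the Newtonian potential of $U_\infty$, and $U_\infty\not\equiv0$. Then $(V_\infty)_r\le0$, so $U_\infty$ is nonincreasing and is positive exactly on an interval $(0,R')$, $R'\le\infty$. There the function $\frac n{n-2}U_\infty^{\gamma-1}$ differs from $V_\infty$ by a constant. It is thus a $W^{1,2}_{loc}$ solution of the subcritical equation \eqref{LE} in $B_{R'}$, and hence regular at the origin. Uniqueness for the radial initial value problem and the continuity of $U_\infty$ show that
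\[
U_\infty(x)=k^nU(kx),\qquad V_\infty(x)=k^{n-2}V(kx)\qquad\mbox{for some }k>0 .
\]
Also $w_L\to W_\infty:=W(k\,\cdot)$ locally uniformly. The relations \eqref{j} are invariant under this scaling.

{\it Step 3: convergence of the functionals.} We pass to the limit in the rescaled integrals $L^{n-4}\cP^2$, $L^{n-4}\cQ^2$ and $L^{n-4}\cN$. The terms containing $v$ or $\tilde v$ converge by \eqref{conv}, since $v_L\to V_\infty$ in $L^2(\R^n)$ and $J_1(s)+j_1(s)^2\le Cs^2$. The other integrands converge boundedly on compact subsets of $\R^n\setminus\{0\}$. Here we use
\[
L^{2n-2}\frac{u^2}{\psi(u)}(Lx)=u_L(L^n+u_L)^{\gamma-1}(1+L^{-n}u_L)^p\to\iota U_\infty^\gamma,
\]
and, if $\iota=1$, $L^2\psi(u(Lx))\to U_\infty^{2/n}$. The contributions of these integrands near $0$ and near infinity are uniformly small. For $\cP^2$ this follows from \eqref{tails} and \eqref{small}. For $\cQ^2$ and $\cN$ it follows from \eqref{ann}, whose rescaled right-hand side is at most $C\min\{\rho^2,\rho^{4-n}\}$. By \eqref{j}, both $L^{n-4}\cP^2$ and $L^{n-4}\cQ^2$ therefore tend to
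\[
\Pi:=\int_{\R^n}\Big((\cA V_\infty)^2+\iota r^2U_\infty^\gamma\Big)>0 .
\]
An integration by parts in $r$ and \eqref{j} give
\[
(n-4)L^{n-4}\cN\to\int_{\R^n}r^{5-2n}\Big(J_1(r^{n-2}V_\infty)+J_2(W_\infty)\Big)_r=\Pi .
\]
Now \eqref{P} and \eqref{small} yield
\[
(n-2)\E+\io v^2\le(1+o(1))\sqrt{(n-4)\cN d},\qquad\cQ^2=(n-4+o(1))\cN .
\]
Since $\io v^2\asymp\cN\asymp L^{4-n}\to\infty$, the first inequality forces $d\to\infty$. So we may replace $d$ by $\D$ in it, and (ii) follows.
\qed

\section{Finite-time blowup: proof of the main results}\label{section5}

{\bf Proof of Theorem~\ref{theo2}.}\quad Part (ii) is Lemma~\ref{main} in case (C), with constant $u_*$ and $v_*$.

For (i), we may assume after an approximation that $u_*$ and $v_*$ are smooth and constant near $0$ and near $\pO$, and that $\io u_*$ is unchanged. For $v_*$ one cuts off $(v_*)_r$, which vanishes at $r=0$ and $r=R$, and then mollifies. We choose $\alpha$ in (S) so close to $\frac2{p+q}$ that $\alpha p_0<n$. Since $U_\eps\le|x|^{-\alpha}$, we can make $\|\chi U_\eps\|_{L^{p_0}(\Omega)}$ arbitrarily small, uniformly in $\eps$, by shrinking the support of $\chi$. Then $1-c_\eps$ and $\|z_\eps\|_{W^{2,p_0}(\Omega)}$ are small too, and the data \eqref{data} lie in the given neighborhood. For small $\eps$, Lemma~\ref{main} gives $\tm\le T_\eps\le T$.

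In both cases the bound $u\le Cr^{-2/\kappa}$ excludes blowup points other than the origin.
\qed

{\bf Proof of Theorem~\ref{theo3}.}\quad Suppose that $\tm=\infty$. By Lemma~\ref{local}, the solution belongs to $\cS$ for $t>0$, and $\E'=\D$ and $\E\ge K(m,M)$. We show that, if $K(m,M)$ is large, then $\E'\ge c\E^\beta$ on $[1,\infty)$ with some $c>0$ and $\beta>1$. This is impossible.

For $n\le4$ the inequality follows from Lemma~\ref{low}. For $n\ge5$, take $\delta$ from Lemma~\ref{high} and fix $\sigma$ with $\max\{\frac{n-3}{n-2},1-\delta\}<\sigma<1$. We claim that
\[
\E\cQ\le\sigma\cN\sqrt\D\qquad\mbox{whenever }\cN\ge\E^\sigma .
\]
This is clear in alternative (ii). In alternative (i), \eqref{QN} gives $\E\cQ/(\cN\sqrt\D)\le C\E^{(1-\delta-\sigma)/2}$, which is at most $\sigma$ for large $K(m,M)$. By the claim and \eqref{Nt}, we have $(\ln\cN)'\le\sigma(\ln\E)'$ whenever $\cN\E^{-\sigma}\ge1$. So $\cN\E^{-\sigma}$ is bounded on $[1,\infty)$. As $2-\sigma<1+\delta$, both alternatives now imply $\D\ge c\E^{2-\sigma}$, as required.

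It remains to find suitable data for $m>m_n$. Take $U_\eps$ and $A_\eps$ from \eqref{profile} with $\alpha=n$ and $m_n<|B_1|A<m$. Let $u_0$ be $U_\eps$ plus the positive constant for which $\io u_0=m$. Let $v_0$ be the corresponding function $\tilde v$, so that $\io v_0=m$. We show that $\F(u_0,v_0)\to-\infty$ as $\eps\to0$.

If $n=2$, then $A>8$, $w=\frac{Ar^2}{2(r^2+\eps)}+O(r^2)$ and $u_0\le C/\eps$. Hence \eqref{Ebound} and \eqref{tilde} give
\[
-\F(u_0,v_0)\ge\pi\Big(\frac{A^2}8-A\Big)\ln\frac1\eps-C\to\infty .
\]
If $n\ge3$, let $V_1$ be the Newtonian potential of $U_1$. Rescaling and using \eqref{Ebound}, \eqref{tilde}, \eqref{G} and Fatou's lemma, we find
\begin{equation}\label{neg}
\liminf_{\eps\to0}\Big(-\eps^{\frac{n-2}2}\F(u_0,v_0)\Big)\ge\frac12\int_{\R^n}|\nabla V_1|^2-\frac n{(n-2)\gamma}\int_{\R^n}U_1^\gamma .
\end{equation}
Since $U_1\le A_1$ and $A^{2/n}>n(n+2)$, we have for $r>0$
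\[
-\frac1\gamma(U_1^\gamma)_r=\frac{(n+2)r}{1+r^2}U_1^\gamma<\frac rnA_1U_1=-U_1(V_1)_r .
\]
Multiplying by $r$ and integrating over $\R^n$ gives $\frac n\gamma\int_{\R^n}U_1^\gamma<\frac{n-2}2\int_{\R^n}|\nabla V_1|^2$. So the right-hand side of \eqref{neg} is positive.
\qed

{\bf Proof of Theorem~\ref{theo1}.}\quad All solutions are global if $p+q<\frac2n$ \cite{TW} or if $q\le0$ \cite{W19}. So let $q>0$ and $p+q\ge\frac2n$. If $p>0$, we apply Theorem~\ref{theo2}. If $p\le0$ and $p+q=\frac2n$, we apply Theorem~\ref{theo3}. If $p\le0$ and $p+q>\frac2n$, radial solutions of any prescribed mass which blow up in finite time are provided by \cite{CS12,CS14,CS15}; this statement is also contained in \cite[Theorem~1.1]{CF}.
\qed

\end{document}
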